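\documentclass[leqno]{article}
\usepackage{amsthm,amsmath,amssymb,enumitem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{question}{Question}
\newcommand{\D}{\mathbb{D}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Spectra via boundary values:\\ Parabolic composition operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the spectrum of every composition operator on $H^2$ whose symbol is
parabolic of zero hyperbolic step. Neither univalence nor boundary regularity is
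assumed. The spectrum is always the union of a closed disk centered at the
origin and a region between two logarithmic spirals. The spirals come from the
boundary values of the displacement of the symbol in a family of approach
regions at the Denjoy-Wolff point, and the radius of the disk comes from the
counting functions of the iterates. This proves Cowen's 1983 conjecture on these
spectra, with the one correction that examples of Bourdon make necessary.
\end{abstract}

\tableofcontents

\section{Introduction}
Let $\D$ be the open unit disk and $H^2$ the Hardy space. Each analytic selfmap
$\phi$ of $\D$ induces a bounded operator $C_\phi f=f\circ\phi$ on $H^2$. We write
$\phi^n$ for the iterates of $\phi$ and begin with a classical companion of the
Julia-Carath\'eodory theorem, see \cite{CM}.

\begin{theorem*}[Denjoy-Wolff]
If $\phi$ has no fixed point in $\D$, then $\phi^n$ converges locally uniformly to
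a point $\zeta\in\partial\D$, at which $\phi$ has the angular derivative
\[
 c=\liminf_{z\to\zeta}\frac{1-|\phi(z)|^2}{1-|z|^2}\leq1 .
\]
\end{theorem*}

Dahlin \cite{Dahlin} showed that the Julia-Carath\'eodory theorem, and the
convergence of the iterates for $c<1$, are statements about reproducing kernels.
His iteration theorem stops at the \emph{parabolic} case $c=1$. The same dividing
line runs through the spectral theory of $C_\phi$. The spectral radius is
$c^{-1/2}$, and if $c<1$ and $\phi$ is analytic on $\overline\D$ and not an
automorphism, then the spectrum $\sigma(C_\phi)$ is the closed disk of that radius
\cite{Kamowitz,Cowen}. See \cite{Jury} for related results in the ball. For $c=1$
the angular derivative does not determine the spectrum, even for linear fractional
maps. We ask which boundary data do.

It is convenient to pass to $\HH=\{z:\Re z>0\}$, sending $0$ to $1$ and $\zeta$ to
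$\infty$. We keep the names $\phi$ and $H^2$ for the transplanted map and space.
By Julia's lemma and the Julia-Carath\'eodory theorem a parabolic map has the form
\[
 \phi(z)=z+p(z),\qquad \Re p\geq0,\qquad
 p(z)/z\to0\text{ nontangentially at }\infty .
\]
Let $d$ be the distance given by the metric $|dz|/\Re z$. The map has \emph{zero
step} if $d(\phi^n(z),\phi^{n+1}(z))\to0$ for some, equivalently every, $z$. This
is the plane/translation case of \cite{Cowen,CM}, and it forces $\Re p>0$. For a
closed interval $\Theta\subset[-\frac\pi2,\frac\pi2]$ put
\[
 \Sigma(\Theta)=\{0\}\cup\{\exp(-te^{i\theta}):t\geq0,\ \theta\in\Theta\},
\]
the region between two logarithmic spirals.

Cowen \cite{Cowen} proved that the spectrum is a single spiral when $p$ is constant,
and that it is contained in a set $\Sigma(\Theta)$ when $\phi$ belongs to a
holomorphic semigroup. He conjectured that it is always a region between two spirals.
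Perturbations of the constant case were treated by Bourdon \cite{Bourdon1} and
G\"ul \cite{Gul}. Later Bourdon \cite{Bourdon2} computed the spectrum for a class of
maps with finitely many smooth points of contact with the boundary. He found that
it can be the union of a spiral and a disk, so that the conjecture fails as stated.
To our knowledge no description was known for general symbols, or even for general
univalent ones.

Two objects are needed for our result. The first is the family of approach regions
\[
 U_\eps=\{z\in\HH:v(z)<\eps\},\qquad v(z)=\frac{|p(z)|}{\Re z}.
\]
Each of them contains the tail of every nontangential region at $\infty$. Let
$\Theta_\phi$ be the set of all limits of $\arg p(z_n)$ along sequences with
$v(z_n)\to0$. We shall see that it is a closed interval $[\theta_1,\theta_2]$. The
second object measures what happens outside these regions. Let
\[
 \omega(z)=\frac{4\Re z}{|z+1|^2},\qquad
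 N_n(w)=\sum_{\phi^n(z)=w}\log\left|\frac{z+1}{z-1}\right|,
\]
where preimages are counted with multiplicity. In the disk these are $1-|z|^2$ and
the Nevanlinna counting function of $\phi^n$. Put
\[
 r_\phi=\sup_{\eps>0}\ \limsup_{n\to\infty}
 \Big(\sup_{w\notin U_\eps}\frac{N_n(w)}{\omega(w)}\Big)^{1/(2n)} .
\]

\begin{theorem}\label{main}
Let $\phi$ be parabolic of zero step.
\begin{enumerate}[label=(\roman*)]
\item If $\Theta_\phi\subset(-\frac\pi2,\frac\pi2)$, then
\[
 \sigma(C_\phi)=\{\lambda:|\lambda|\leq r_\phi\}\cup\Sigma(\Theta_\phi).
\]
\item If $\Theta_\phi$ contains $\frac\pi2$ or $-\frac\pi2$, then
$\sigma(C_\phi)=\overline\D$.
\end{enumerate}
\end{theorem}

\noindent Thus the disk found by Bourdon is the only way in which Cowen's conjecture
can fail. The regions $U_\eps$ cannot be replaced by nontangential ones, see
Example~\ref{ex:tangential}.

Several of our tools are classical. We use the Koenigs function of Baker and
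Pommerenke \cite{BP}, N\"orlund's contour integral for difference equations
\cite{Norlund}, counting functions as in Shapiro \cite{Shapiro}, and H\"ormander's
estimate \cite{Hormander}. Interpolation along orbits, and rotation of the spectrum
by an intertwining multiplier, go back to \cite{Kamowitz,Cowen}. The main difficulty
is to show that the spectrum has no holes when nothing is known about $\phi$ near
the boundary.

In \S2 we collect the preliminaries. Part (i) of the theorem is proved in
\S3.1--\S3.4 and part (ii) in \S3.5. Consequences and examples follow in \S4, and
\S5 lists some questions.

\section{Preliminaries}
From now on $\phi$ is parabolic of zero step, $r=r_\phi$ and $\Theta=\Theta_\phi$.
The letters $c$ and $C$ denote positive constants that may change from line to line.
We write $D(z,R)$ for hyperbolic disks, $b_w(z)=(z-w)/(z+\bar w)$ and
$\rho(z,w)=|b_w(z)|$.

\subsection{Reproducing kernels and counting functions}
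The reproducing kernel $k$ of $H^2$ satisfies $k(z,z)=1/\omega(z)$. Hence
$|f(z)|\leq\|f\|\omega(z)^{-1/2}$, and the zero free function $\kappa_w=\omega(w)k_w$
satisfies
\[
 \kappa_w(w)=1,\qquad|\kappa_w|\leq2,\qquad\|\kappa_w\|^2=\omega(w).
\]
The function $\log\omega$ is $1$-Lipschitz for $d$. Since $\phi$ has zero step,
\[
 K_n=1/\omega(\phi^n(1))=e^{o(n)} .
\]
We use three standard facts, see \cite{CM,Shapiro}. First, $\|C_\phi^n\|^2\leq4K_n$,
so $\sigma(C_\phi)\subset\overline\D$. Second, $N_n(w)$ is at most the mean of $N_n$
over any circle centered at $w$ whose closed disk lies in
$\HH\setminus\{\phi^n(1)\}$. Third, Littlewood's inequality
$N_n(w)\leq-\log\rho(w,\phi^n(1))$ holds. It gives
\begin{equation}\label{littlewood}
 N_n(w)\leq CK_n\,\omega(w)\qquad\text{if }\rho(w,\phi^n(1))\geq\tfrac12 .
\end{equation}

Let $L^2=L^2(\HH,\omega\,dA)$, let $A$ be its subspace of analytic functions, and put
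$Ta=(a\circ\phi)\phi'$. A change of variables gives
\begin{equation}\label{change}
 \|T^na\|^2=\int|a|^2q_n\,\omega\,dA,\qquad
 q_n(w)=\sum_{\phi^n(z)=w}\frac{\omega(z)}{\omega(w)}\leq\frac{2N_n(w)}{\omega(w)} .
\end{equation}
Littlewood's inequality, used at two base points with distinct images, shows that
$q_1$ is bounded. So $T$ is bounded on $L^2$. The map $f\mapsto f'$ is an isomorphism
of $H^2/\C$ onto $A$. Therefore, for $\lambda\neq1$, the operator $C_\phi-\lambda$ is
invertible on $H^2$ if and only if $T-\lambda$ is invertible on $A$.

\begin{lemma}\label{tree}
Let $f\in H^2$ and $g=f\circ\phi-\lambda f$. If $g$ is divisible by $b_w\circ\phi^l$
for each $1\leq l\leq n$, then
\[
 |f(w)|^2\min(1,N_n(w))\leq2|\lambda|^{2n}\|f\|^2 .
\]
\end{lemma}
\begin{proof}
We have $\lambda^nf=f\circ\phi^n-\sum_{j<n}\lambda^{n-1-j}g\circ\phi^j$. Hence
$\lambda^nf-f(w)$ is divisible by the Blaschke product $B$ with the zeros of
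$b_w\circ\phi^n$. Projecting onto $H^2\ominus BH^2$ gives
$|f(w)|^2(1-|B(1)|^2)\leq|\lambda|^{2n}\|f\|^2$, and $|B(1)|=e^{-N_n(w)}$.
\end{proof}

\subsection{Approach regions}
Since $p(z)/z\to0$, the Herglotz representation of $p$ has no linear term. So there is
a nonzero positive measure $\mu$ on $\R$ with
\begin{equation}\label{herglotz}
 \tau(z):=\frac{\Re p(z)}{\Re z}=\int\frac{d\mu(t)}{|z-it|^2},\qquad
 p'(z)=-\int\frac{d\mu(t)}{(z-it)^2}.
\end{equation}

\begin{lemma}\label{regions}
\begin{enumerate}[label=(\roman*)]
\item $|p'|\leq\tau\leq v$, and $\log v$, $\log\tau$ are $2$-Lipschitz for $d$.
\item $v$ and $\tau$ decrease to $0$ along horizontal lines. Each $U_\eps$ is connected,
and any bounded set misses $U_\eps$ when $\eps$ is small.
\item $\log(1+v(z))\leq d(z,\phi(z))\leq v(z)$. Hence $v\circ\phi^n\to0$, and
$\phi^n(U_\eps)\subset U_{2\eps}$ for all $n$ if $\eps\leq1$.
\end{enumerate}
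\end{lemma}
\begin{proof}
Part (i) follows from \eqref{herglotz}. In particular $|p'/p|\leq1/\Re z$, so $v$ is
monotone, and $\tau$ is monotone by \eqref{herglotz}. As $v\to0$ nontangentially, two
points of $U_\eps$ can be joined by moving far to the right and then vertically. If
$|x+iy|\leq R$, then $v(x+iy)\geq v(R+iy)\geq c_R>0$.

For (iii), measure the segment $[z,\phi(z)]$, and note that $|z'-z|\leq(e^R-1)\Re z$
on $D(z,R)$. The steps along an orbit decrease by the Schwarz-Pick lemma.
\end{proof}

It follows that $\Theta=\bigcap_\eps\overline{\arg p(U_\eps)}$ is a nonempty closed
interval, and by \eqref{littlewood} that $r\leq1$. The next lemma explains the role
of $r$.

\begin{lemma}\label{reduction}
Let $|\lambda|>r$ and $\eps>0$. If measurable functions $a,b$ satisfy
$|\lambda||a|\leq|Ta|+|b|$ on $\HH$, then $\|a\|\leq C(\|1_{U_\eps}a\|+\|b\|)$.
\end{lemma}
\begin{proof}
Let $E=\HH\setminus U_\eps$ and $b_1=1_E(|b|+|T(1_{U_\eps}a)|)$. Then
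$|\lambda||1_Ea|\leq|T(1_Ea)|+b_1$. Every orbit eventually stays outside $E$, so
iteration gives $|1_Ea|\leq\sum_{n\geq0}|\lambda|^{-n-1}|T^nb_1|$. By \eqref{change}
and the definition of $r$, the sum has norm at most $C\|b_1\|$.
\end{proof}

\subsection{The Koenigs function}
Baker and Pommerenke \cite{BP} proved that
$(\phi^n-\phi^n(1))/(\phi^{n+1}(1)-\phi^n(1))$ converges locally uniformly to an analytic
function $h$ with $h\circ\phi=h+1$.

\begin{lemma}\label{koenigs}
For small $\eps_0$ the function $h$ is injective on $U_{e^2\eps_0}$. For
$z\in U_{\eps_0}$ we have $h'(z)p(z)=1+O(v(z))$, and $h(D(z,1))$ contains the Euclidean
disk of radius $c/v(z)$ about $h(z)$.
\end{lemma}
\begin{proof}
Let $\eps$ be small. If $z,z'\in U_{2\eps}$ have the same image under $\phi$, then
$d(z,z')<4\eps$. Since $|p'|<1$ on the convex set $D(z,4\eps)$, we get $z=z'$. Thus every
$\phi^n$ is injective on $U_\eps$, and so is $h$ by Hurwitz's theorem. Put
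$\eps_0=e^{-2}\eps$. For $z\in U_{\eps_0}$, the function $h$ is univalent on $D(z,1)$.
Koebe's distortion theorem gives $1=h(z+p(z))-h(z)=h'(z)p(z)(1+O(v(z)))$, and the
one quarter theorem gives the last claim.
\end{proof}

We let $\psi$ denote the inverse of $h|_{U_{\eps_0}}$. Then $\phi(\psi(u))=\psi(u+1)$
whenever both sides are defined.

\section{Main theorem}
In \S3.1--\S3.4 we assume that $\Theta=[\theta_1,\theta_2]\subset(-\frac\pi2,\frac\pi2)$.
Since the spectrum is closed, Propositions \ref{resolvent}, \ref{disk} and \ref{spirals}
together prove Theorem \ref{main}(i).

\subsection{A Lipschitz model}
Decrease $\eps_0$ so that $|\arg p|$ and $|\arg h'|$ are at most some
$\theta_*<\frac\pi2$ on $U_{\eps_0}$. Since $\tau$ is monotone along horizontal lines,
\begin{equation}\label{transversal}
 \tau\geq\min(v,\eps_0)\cos\theta_*\qquad\text{on }\HH .
\end{equation}
Let $V$ be the closed sector $|\arg u|\leq\vartheta$, where
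$2\vartheta=\frac\pi2-\theta_*$. Take $z\in U_{\eps'}$ with $\eps'$ small, and lift a ray
of $h(z)+V$ by $h$, starting at $z$. As long as the lift is in $U_{\eps_0}$, it has
bounded hyperbolic speed and stays in the cone $z+\{|\arg|\leq\theta_*+\vartheta\}$.
On this cone $v\leq Cv(z)$ by Lemma \ref{regions}. So the whole ray lifts, and
\[
 \Omega=h(U_{\eps'})+V\subset h(U_{C\eps'}).
\]
By Lemma \ref{koenigs} we can fix $\eps'$ so that $\psi$ is defined on the Euclidean
$3$-neighborhood of $\Omega$. We have $\Omega+V=\Omega$, and $\Omega\neq\C$ by Liouville's
theorem. Hence
\[
 \Omega=\{x+iy:x>\gamma(y)\}
\]
for a Lipschitz function $\gamma:\R\to\R$. Put $\delta(u)=\Re u-\gamma(\Im u)$. Since
$|\psi'|/\Re\psi$ is comparable to $v\circ\psi$, the Schwarz-Pick lemma and Lemma
\ref{koenigs} give
\begin{equation}\label{depth}
 c\leq(1+\delta(u))\,v(\psi(u))\leq C,\qquad u\in\overline\Omega .
\end{equation}
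Let $\Omega^+$ be the $2$-neighborhood of $\Omega$. Joining two of its points by a path
that first moves to the right, we get $d(\psi(u),\psi(u'))\leq C\log(2+|u-u'|)$. So the
weight $W=\omega\circ\psi$ satisfies
\begin{equation}\label{weight}
 W(u)\leq C(1+|u-u'|)^CW(u'),\qquad u,u'\in\Omega^+ .
\end{equation}
In particular $f\circ\psi$ and $(a\circ\psi)\psi'$ grow at most polynomially on $\Omega^+$
for $f\in H^2$ and $a\in A$. This justifies the shifts of contours below. All contours are
oriented upward.

\begin{lemma}\label{slopes}
As $y'-y\to\infty$, the lower and upper limits of $(\gamma(y')-\gamma(y))/(y'-y)$ are
$\tan\theta_1$ and $\tan\theta_2$.
\end{lemma}
\begin{proof}
Let $u_n\in\Omega$ with $R_n=\delta(u_n)\to\infty$. By \eqref{depth} this means that
$z_n=\psi(u_n)$ satisfies $v(z_n)\to0$. Along a subsequence the domains
$(\Omega-u_n)/R_n$ converge to a Lipschitz graph domain
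$\Omega_\infty=\{x>\gamma_\infty(y)\}$. The univalent maps
\[
 u\mapsto\frac{\psi(u_n+R_nu)-i\Im z_n}{\Re z_n}
\]
send $0$ to $1$. Their ranges lie in $\HH$ and eventually contain any compact subset of
$\HH$. By Carath\'eodory's kernel theorem a subsequence converges to a conformal map
$\Psi$ of $\Omega_\infty$ onto $\HH$.

By Lemma \ref{koenigs}, $\arg\Psi'$ takes its values in $\Theta$. So $\Re\Psi$ increases
along the positive axis, and $\Psi(\infty)=\infty$. By the F.~and M.~Riesz theorem on
conformal maps with rectifiable boundary \cite[Chapter 6]{Pom}, the bounded harmonic
function $\arg\Psi'$ has boundary values $\arctan\gamma_\infty'$ almost everywhere. Hence
these two functions have the same essential infimum and supremum.

Given $y_n'-y_n\to\infty$, choose $u_n$ with $\Im u_n=y_n$ and $R_n=y_n'-y_n$. Any limit
of the chord slopes is then of the form $\int_0^1\gamma_\infty'$, which lies in
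$[\tan\theta_1,\tan\theta_2]$. Conversely, given $\theta\in\Theta$, choose $z_n$ with
$\arg p(z_n)\to\theta$. Then $\arg\Psi'(0)=\theta$, while $\gamma_\infty'$ lies between
the two limits in the statement. So $\tan\theta$ does too.
\end{proof}

\subsection{The resolvent}
\begin{proposition}\label{resolvent}
If $r<|\lambda|\leq1$ and $\lambda\notin\Sigma(\Theta)$, then
$\lambda\notin\sigma(C_\phi)$.
\end{proposition}
\begin{proof}
By assumption we can write $\lambda=e^{-\beta}$ with
\[
 \Im\beta-2\pi<\Re\beta\tan\theta_1\leq\Re\beta\tan\theta_2<\Im\beta .
\]
Let $\mathcal K(\xi)=e^{\beta\xi}/(e^{2\pi i\xi}-1)$, so that
$\mathcal K(\xi+1)=\mathcal K(\xi)/\lambda$. For $u\in\Omega$ let $\Gamma_u$ be the
horizontal translate of $\partial\Omega$ through $u-\frac12$. It stays at a fixed distance
from $u+\mathbb Z$. Far up $|\mathcal K(\xi)|$ is comparable to $|e^{\beta\xi}|$, and far
down to $|e^{(\beta-2\pi i)\xi}|$. Lemma \ref{slopes} therefore gives
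\[
 |\mathcal K(\xi-u)|\leq Ce^{-c|\xi-u|},\qquad\xi\in\Gamma_u,
\]
uniformly in $u$. For $G$ analytic and of polynomial growth on $\Omega^+$ define
\[
 (SG)(u)=\frac1\lambda\int_{\Gamma_u}\mathcal K(\xi-u)G(\xi)\,d\xi .
\]
Locally in $u$ the contour may be kept fixed, so $SG$ is analytic on $\Omega$. The only pole
between $\Gamma_u$ and $\Gamma_u+1$ is $\xi=u$. Thus the residue theorem gives
\begin{equation}\label{inverse}
 (SG)(u+1)-\lambda(SG)(u)=G(u),\qquad S\big(G(\cdot+1)-\lambda G\big)=G .
\end{equation}
By the second identity, a solution $a\in A$ of $Ta=\lambda a$ has $(a\circ\psi)\psi'=0$.
So $T-\lambda$ is injective.

Let $b\in A$ and $G=(b\circ\psi)\psi'$. By the mean value inequality,
\[
 |SG(u)|\leq C\int_{\Omega^+}e^{-c|\xi-u|}|G(\xi)|\,dA(\xi).
\]
With \eqref{weight} and Young's inequality this yields
$\int_\Omega|SG|^2W\,dA\leq C\|b\|^2$. Define $a=((SG)\circ h)h'$ on $\psi(\Omega)$. This
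set is invariant under $\phi$, and $Ta-\lambda a=b$ holds on it by \eqref{inverse}. Every
orbit enters it, so the formulas
\[
 a=\lambda^{-n}T^na-\sum_{j<n}\lambda^{-j-1}T^jb
\]
extend $a$ consistently to an analytic solution on $\HH$. Since
$U_{\eps'}\subset\psi(\Omega)$, Lemma \ref{reduction} shows that $a\in A$.
\end{proof}

\subsection{The disk}
\begin{proposition}\label{disk}
If $0<|\lambda_0|<r$, then $\lambda_0\in\sigma(C_\phi)$.
\end{proposition}
\begin{proof}
Suppose that $R(\lambda)=(C_\phi-\lambda)^{-1}$ exists on a closed disk
$\Delta\subset\D\setminus\{0\}$ centered at $\lambda_0$, and put $s=|\lambda_0|$. Fix a
small $\eps$, much smaller than $\eps'$, and call $w$ \emph{fast} if $v(w)\geq\eps$. Since
$s<r$, there are arbitrarily large $M$ for which some fast $w$ satisfies
\begin{equation}\label{heavy}
 N_M(w)\geq s^{2M}\omega(w).
\end{equation}
Write $w_l=\phi^l(w)$. Uniformly over fast $w$ we have
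\begin{equation}\label{separation}
 \rho(w,w_l)\geq c\quad(l\geq1),\qquad\prod_{l=1}^n\rho(w,w_l)\geq e^{-o(n)} .
\end{equation}
Indeed $\tau(w)\geq c$ by \eqref{transversal}, so $\Re w_l\geq(1+c)\Re w$. If
$d(w,w_l)\leq R$, then $\Re w_l\leq e^R\Re w$ and
$\Re w_{l+1}\geq(1+ce^{-2R})\Re w_l$. So the number of such $l$ is bounded in terms of $R$,
and \eqref{separation} follows.

\emph{Step 1: moving to the edge of $U_\eps$.} Let $w$ be fast and satisfy \eqref{heavy}.
Put
\[
 g=\kappa_w\prod_{l=1}^M(b_w\circ\phi^l)\,b_{w_l},\qquad f_\lambda=R(\lambda)g .
\]
Then $|g(w)|\geq e^{-o(M)}$ and $\|f_\lambda\|^2\leq C\omega(w)$. The analytic function
$\lambda\mapsto f_\lambda(w)$ is bounded by $C$ on $\Delta$. By Lemma \ref{tree} it is also
bounded by $C(|\lambda|/s)^M$, so it is exponentially small on a fixed subdisk. Fix an
interior point $\lambda_1$ of $\Delta$ with $|\lambda_1|>s$. The two constants theorem gives
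$|f_{\lambda_1}(w)|\leq Ce^{-cM}$. Since $g$ vanishes at $w_1,\dots,w_M$,
\[
 f_{\lambda_1}(w_l)=\lambda_1^{l-1}\big(\lambda_1f_{\lambda_1}(w)+g(w)\big),
 \qquad1\leq l\leq M.
\]
Comparing with $|f(z)|\leq\|f\|\omega(z)^{-1/2}$, we get
\begin{equation}\label{forward}
 \omega(w)\geq e^{-o(M)}|\lambda_1|^{2l}\omega(w_l),\qquad0\leq l\leq M .
\end{equation}
As $N_M(w_M)\geq\omega(w)/2$, the point $w_M$ again satisfies \eqref{heavy} when $M$ is
large. If $w_1,\dots,w_M$ are all fast, replace $w$ by $w_M$ and repeat. This process ends,
because $v(w_l)\to0$. We then have $0\leq l<M$ with $w_l$ fast and $w_{l+1}\in U_\eps$.
Use $N_{M+l}(w_l)\geq N_M(w)$ and \eqref{forward}, rename $w_l$ as $w$, and put $n=M+l$.
We have found arbitrarily large $n$ and points $w$ with
\begin{equation}\label{edge}
 v(w)\geq\eps>v(w_1),\qquad N_n(w)\geq e^{-o(n)}s^{2n}\omega(w).
\end{equation}

\emph{Step 2: a linear relation.} Fix $\lambda=e^{-\beta}\in\Delta$ with $|\lambda|<s$. We
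shall find boundedly many points $a_1,\dots,a_m$ with
\[
 d(a_j,w)\leq Cn^{-3},\qquad d(a_j,a_l)\geq cn^{-3}\ \ (j\neq l),\qquad N_n(a_j)\geq N_n(w),
\]
and numbers $c_j$ with $|c_j|\leq c_1=1$, such that
\begin{equation}\label{relation}
 \Big|\sum_jc_jf(\phi(a_j))\Big|
 \leq C\sup_{\Re z\geq(1+c)\Re w}|g(z)|+C|\lambda|^n\frac{\|f\|}{\omega(w)^{1/2}}
\end{equation}
whenever $f\in H^2$ and $g=f\circ\phi-\lambda f$. Put $u_0=h(w_1)$.

Suppose first that $v(w_1)<n^{-2}$. By \eqref{depth} the points $\psi(u_0-l)$,
$1\leq l\leq n$, are defined and lie within distance $C/n$ of $w_1$. We have
\[
 f(w_1)=\lambda^nf(\psi(u_0-n))+\sum_{l=1}^n\lambda^{l-1}g(\psi(u_0-l)).
\]
Moreover $\Re w_1\geq(1+c)\Re w$ and $\omega(w_1)\geq c\,\omega(w)$. So \eqref{relation} holds
with $m=1$ and $a_1=w$.

Suppose next that $v(w_1)\geq n^{-2}$. Fix an even $m$ with $m\pi\sin\vartheta>|\beta|$. By
the mean value inequality for $N_n$, each circle $|z-w|=jn^{-3}\Re w$, $1\leq j\leq m$,
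contains infinitely many points with $N_n\geq N_n(w)$. Choose one, $a_j$, on each circle, so
that the numbers $u_j=h(\phi(a_j))$ are distinct. Then $|u_j-u_0|\leq C/n$ by Lemma
\ref{koenigs}. Let $\Gamma=u_0-\frac12+\partial V$ and
\[
 \mathcal K(\xi)=\frac{e^{\beta(\xi-u_0)}}{\prod_{j=1}^m\sin\pi(\xi-u_j)} .
\]
Then $\mathcal K(\xi+1)=\mathcal K(\xi)/\lambda$, and
$|\mathcal K(\xi)|\leq Ce^{-c|\xi-u_0|}$ on $\Gamma$. The residue theorem between $\Gamma$ and
$\Gamma+1$ gives
\[
 \int_\Gamma\mathcal K\cdot(g\circ\psi)\,d\xi
 =2\pi i\lambda\sum_{j=1}^m\operatorname{Res}_{u_j}(\mathcal K)\,f(\phi(a_j)).
\]
The residues are bounded away from zero. Divide by the largest one and renumber.

To obtain \eqref{relation} it remains to see that $\Re\psi\geq(1+c)\Re w$ on $\Gamma$. As
$\Re\psi$ increases in the directions of $V$, it suffices to check the vertex $u_0-\frac12$.
If $w\in U_{\eps_0}$, then $w=\psi(u_0-1)$, and the claim follows from
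$|\arg\psi'|\leq\theta_*$ and $v(w)\geq\eps$. Otherwise
$\Re w_1\geq(1+\eps_0\cos\theta_*)\Re w$ by \eqref{transversal}, while
$d(w_1,\psi(u_0-\frac12))\leq C\eps$. The claim follows because $\eps$ is much smaller than
$\eps_0$.

\emph{Step 3: a contradiction.} Choose $\alpha>0$ with $e^\alpha|\lambda|<s$. Put
\[
 g(z)=\kappa_w(z)\exp\Big(-\alpha n\frac{z-w}{\Re w}\Big)
 \prod_{j=2}^mb_{a_j}(z)\prod_{j=1}^m\prod_{l=1}^nb_{a_j}(\phi^l(z))
\]
and $f=R(\lambda)g$. Then $\|f\|\leq Ce^{\alpha n}\omega(w)^{1/2}$, so the right side of
\eqref{relation} is exponentially small in $n$. By Lemma \ref{tree} and \eqref{edge}, so is
each $f(a_j)$. The sum on the left side equals $g(a_1)+\lambda\sum_jc_jf(a_j)$. Hence $g(a_1)$
is exponentially small. But $|g(a_1)|\geq e^{-o(n)}$ by \eqref{separation}.
\end{proof}

\subsection{The spirals}
\begin{proposition}\label{spirals}
If $\lambda\in\Sigma(\Theta)$ and $r<|\lambda|<1$, then $\lambda\in\sigma(C_\phi)$.
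\end{proposition}
\begin{proof}
Write $\lambda=e^{-\beta}$ with $\arg\beta\in\Theta$, and suppose that
$\lambda\notin\sigma(C_\phi)$. H\"ormander's theorem \cite{Hormander} says that
$\bar\partial e=F$ has a solution in $\D$ with
$\int|e|^2(1-|z|^2)\,dA\leq C\int|F|^2(1-|z|^2)^3\,dA$. Transplanted to $\HH$, it says that
every smooth $a\in L^2$ can be written as $a_0+e$ with $a_0\in A$ and
$\|e\|\leq C\|(\Re z)\bar\partial a\|$. If $Ta=\lambda a$, then
$(T-\lambda)a_0=-(T-\lambda)e$, and therefore
\begin{equation}\label{dbar}
 \|a\|\leq C\|(\Re z)\bar\partial a\| .
\end{equation}
For real $\chi\in C_c^\infty(\R)$ take $a=\chi(\Im h)e^{-\beta h}h'$. Then $Ta=\lambda a$ and
\[
 a_1:=(\Re z)|\bar\partial a|=\tfrac12|\chi'(\Im h)e^{-\beta h}h'|\cdot|h'|\Re z .
\]
The factor $|h'|\Re z$ increases along orbits by the Schwarz-Pick lemma, so
$|\lambda|a_1\leq|Ta_1|$. By Lemma \ref{reduction} the norms of $a$ and $a_1$ are comparable to
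their norms over $\psi(\Omega)$. Put
\[
 m(y)=\Re\big(\beta(\gamma(y)+iy)\big),\qquad\Lambda(y)=e^{-2m(y)}W(\gamma(y)+iy).
\]
Integrate along horizontal lines in $\Omega$, using $\Re\beta>0$, \eqref{depth} and
\eqref{weight}. We find that $a\in L^2$ and that \eqref{dbar} becomes
\[
 \int\chi^2\Lambda\,dy\leq C\int(\chi')^2\Lambda\,dy .
\]
Fix $y$ and let $I_n=\int_{y-n}^{y+n}\Lambda$. A cutoff $\chi$ gives
$I_n\leq C(I_{n+1}-I_n)$. The values of $\Lambda$ on a unit interval are comparable, so
$\max_\pm\Lambda(y\pm n)\geq c(1+c)^n\Lambda(y)$. By \eqref{weight} there is then an $L$ such
that
\[
 \min_\pm m(y\pm L)\leq m(y)-1\qquad\text{for all }y .
\]
Consider the integers $j$ for which $m(jL+L)\leq m(jL)-1$. If this fails for $j$, then
$m(jL-L)\leq m(jL)-1$, and it fails for $j-1$ too. By Lemma \ref{slopes} and
$\arg\beta\in\Theta$, the slopes of long chords of the Lipschitz function $m$ have upper limit
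$\geq0$ and lower limit $\leq0$. So the inequality holds for some $j$ and fails for some $j$.
We conclude that
\[
 m(y)\leq C-c|y| .
\]

It follows that
\[
 \ell(f)=\int_{\partial\Omega+t}f(\psi(u))e^{\beta u}\,du
\]
is a bounded functional on $H^2$ that does not depend on $t\geq0$. It satisfies
$\ell(f\circ\phi)=\lambda\ell(f)$. Since $C_\phi-\lambda$ is onto, $\ell=0$. Hence
\[
 \Phi_t(\zeta)=\int_{\partial\Omega+t}\frac{e^{\beta u}\,du}{\psi(u)-\zeta}
\]
vanishes for $\Re\zeta<0$. Let $u_0\in\Omega$ have distance at least $1$ from
$\partial\Omega$. By \eqref{depth} and Lemma \ref{regions}(ii), for large $t$ the function
$\Phi_t$ is analytic in a disk about $0$ that contains $\psi(u_0)$. So $\Phi_t(\psi(u_0))=0$.
Koebe's theorem gives $|\psi(u)-\psi(u_0)|\geq\frac14|\psi'(u_0)|$ for $|u-u_0|\geq1$. Moving
the contour back to $\partial\Omega$, we obtain
\[
 \frac{2\pi|e^{\beta u_0}|}{|\psi'(u_0)|}=|\Phi_0(\psi(u_0))|\leq\frac C{|\psi'(u_0)|}.
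\]
This is false when $u_0$ is large and positive.
\end{proof}

\subsection{The tangential case}
We now prove Theorem \ref{main}(ii). Assume that $\Theta$ contains $\frac\pi2$ or
$-\frac\pi2$, and suppose that the resolvent exists on a closed disk
$\Delta\subset\D\setminus\{0\}$. We shall follow an orbit that starts where $\phi$ is almost a
vertical translation, and show that its steps cannot decrease to zero.

For $z=x+iy$ let $I(z)=[y-10x,y+10x]$. The concentric interval $K$ times as long is denoted by
$KI(z)$. The following lemma excludes a largest scale at which $\mu$ is concentrated.

\begin{lemma}\label{rigidity}
There are an absolute constant $0<c_0<10^{-4}$ and constants $\eta_0,\eps_1>0$ such that no
point $z=x+iy$ and closed interval $I\subset I(z)$ satisfy both of the following.
\begin{enumerate}[label=(\alph*)]
\item $v(z)\leq\eps_1$, $\ \tau(z)\leq8c_0v(z)$, $\ x\leq\eps_1|z+1|$ and
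$\ 0<|I|\leq v(z)^2x$.
\item $\mu(I)\geq\eta_0|I|^2$, and $\mu(I')\leq16\eta_0|I|^2$ for every interval
$I'\subset3I(z)$ of length $|I|$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $J$ be a large integer, to be fixed in Step 3, and let $\eta_0$ be a small absolute multiple
of $1/J$. The constants $c,C$ in this proof do not depend on $J$. Suppose that there is a sequence
of pairs $(z,I)$, indexed by $\nu$, that satisfy (a) and (b) with $\eps_1\to0$. We mostly suppress
the index.

\emph{Step 1: orbits near $I$.} Consider the rectangle
\[
 B=\{w:|I|/20\leq\Re w\leq x,\ \Im w\in2I(z)\}.
\]
Split the integral in \eqref{herglotz} at $3I(z)$. By (b),
\[
 \tau(w)\leq C\eta_0|I|/\Re w+C\tau(z),\qquad w\in B,
\]
with $C$ absolute. Integrating $|p'|\leq\tau$ gives
$|p(w)-p(z)|\leq C|I|\log(20x/|I|)+C\tau(z)x$. If $c_0$ is small and $\nu$ is large, (a) now gives
\begin{equation}\label{rectangle}
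 \tau\leq\frac1{2J},\qquad|p-p(z)|\leq\frac{|p(z)|}{10}\qquad\text{on }B .
\end{equation}
Also $|w+1|/|z+1|\to1$ uniformly on $B$. Let $y_I$ be the midpoint of $I$ and put
$\zeta=|I|+iy_I$. Any fixed number of iterates of $\zeta$ eventually lie in $B$. Their real parts
are $O(|I|)$, while their mutual distances are at least $|p(z)|/2\geq|I|/(2v(z))$. Thus
\begin{equation}\label{thin}
 d(\phi^j(\zeta),\phi^l(\zeta))\to\infty\qquad\text{for fixed }j\neq l .
\end{equation}

Next let $w\in D(\zeta,1)$. By \eqref{rectangle} the map $w'\mapsto w-p(w')$ sends the rectangle
\[
 \tfrac12\Re w\leq\Re w'\leq\Re w,\qquad|\Im(w'-w)|\leq2|p(z)|
\]
into itself. A fixed point is a preimage of $w$ under $\phi$, with
$\Re w'\geq\Re w/(1+\frac1{2J})$. This can be repeated $J$ times without leaving $B$. Together with
\eqref{littlewood} and \eqref{change}, we obtain for large $\nu$
\begin{equation}\label{qbounds}
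 q_J\geq c\ \text{ on }D(\zeta,1),\qquad q_J\leq CK_J\ \text{ on }D(\zeta,R)\text{ for each fixed }R .
\end{equation}

\emph{Step 2: rotating the gap.} Choose a root of unity $\varpi$, of order $m$, such that the disks
$\varpi^l\Delta$ cover an annulus $s_1\leq|\lambda|\leq s_2$ with $0<s_1<s_2<1$. Fix $n$. By
\eqref{thin} and Pick's theorem there is an analytic $F$ with $\|F\|_\infty\leq1+o(1)$ and
$F(\phi^j(\zeta))=\varpi^j$ for $j<n$. Form $\frac1n\sum_{j<n}\varpi^{-j}F\circ\phi^j$, and let $n$
grow slowly with $\nu$. This gives functions $F_\nu$ with
\[
 \|F_\nu\|_\infty\to1,\qquad F_\nu(\zeta)=1,\qquad\|F_\nu\circ\phi-\varpi F_\nu\|_\infty\to0 .
\]
From here on limits in $\nu$ are taken along a free ultrafilter. Let $\mathcal A$ be the ultrapower of
$A$, that is, the Hilbert space of bounded sequences $(a_\nu)$ with norm $\lim\|a_\nu\|$, modulo null
sequences. The operator $T$ acts on it coordinatewise. Multiplication by $(F_\nu)$ is a contraction $M$
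with $TM=\varpi MT$.

The subspace $\mathcal E=\ker(M^m-1)$ is invariant under $M$, $T$ and $(T-\lambda)^{-1}$ for
$\lambda\in\Delta$, and $M$ is unitary on it. Hence $T|_{\mathcal E}$ is unitarily equivalent to
$\varpi T|_{\mathcal E}$. Its resolvent therefore exists on the whole annulus, with norm at most
$\max_\Delta\|(T-\lambda)^{-1}\|$. Let $Q$ be the Riesz projection of $T|_{\mathcal E}$ for
$|\lambda|<s_1$. The Riesz calculus gives, for $\mathbf a\in\mathcal E$ and $j\geq0$,
\begin{equation}\label{dichotomy}
 \|T^jQ\mathbf a\|\leq Cs_1^j\|\mathbf a\|,\qquad
 \|\mathbf a-Q\mathbf a\|\leq Cs_2^{-j}\|T^j\mathbf a\|,
\end{equation}
and $\mathbf a-Q\mathbf a=T\mathbf b$ for some $\mathbf b$ with $\|\mathbf b\|\leq C\|\mathbf a\|$.

\emph{Step 3: localizing at $\zeta$.} Let $A_0$ be the space of analytic functions in
$L^2(\HH,\Re w\,dA)$. Write $w_\nu=|I|w+iy_I$. The formula
\[
 (V_\nu a)(w)=2|I|^{3/2}\frac{a(w_\nu)}{w_\nu+1}
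\]
defines a unitary map of $A$ onto $A_0$. Put $\iota a=(V_\nu^{-1}a)$, and let $\pi(a_\nu)$ be the weak
limit of $V_\nu a_\nu$, so that $\pi\iota=1$. By the maximum principle $F_\nu(w_\nu)\to1$ locally
uniformly, so $\iota A_0\subset\mathcal E$. Let $\tilde q_j(w)$ be the weak star limit of $q_j(w_\nu)$, and
put
\[
 E_j(a)=\int|a|^2\tilde q_j\Re w\,dA .
\]
By \eqref{change}, $E_j(a)=\|T^j\iota a\|^2$. Moreover $E_j(\pi\mathbf a)\leq\|T^j\mathbf a\|^2$, since the
weak convergence defining $\pi$ is locally uniform. By \eqref{dichotomy} the operator $P=\pi Q\iota$
satisfies
\begin{equation}\label{local}
 E_j(Pa)\leq Cs_1^{2j}\|a\|^2,\qquad\|a-Pa\|^2\leq Cs_2^{-2j}E_j(a).
\end{equation}
Hence $P$ is a bounded projection onto $\mathcal S=\{a:E_j(a)=O(s_1^{2j})\}$. This subspace is invariant
under multiplication by $b_1(w)=(w-1)/(w+1)$.

We claim that $\mathcal S=\{0\}$. If not, comparing orders of vanishing at $1$ gives a unit vector
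$e\in\mathcal S$ orthogonal to $b_1\mathcal S$. By \eqref{local} and \eqref{qbounds}, $|e|\leq Cs_1^J$ on
$D(1,\frac12)$. Put
\[
 e_1=\frac{e-4e(1)(w+1)^{-2}}{b_1}\in A_0 .
\]
Then $|e_1|\leq Cs_1^J$ on $D(1,\frac12)$, and $|e_1|\leq C(|e|+s_1^J|w+1|^{-2})$ elsewhere. So
$E_J(e_1)\leq CK_Js_1^{2J}$ by \eqref{qbounds}. Consequently
\[
 1\leq\|e-b_1Pe_1\|\leq\|e_1-Pe_1\|+Cs_1^J\leq CK_J^{1/2}(s_1/s_2)^J .
\]
Since $K_J=e^{o(J)}$, we can fix $J$ at the outset so that this is false. The claim follows.

\emph{Step 4.} As $P=0$, every $a\in A_0$ equals $\pi T\mathbf b$ with $\|\mathbf b\|\leq C\|a\|$. For
$b\in A$, the Schwarz-Pick lemma and the mean value inequality give
\[
 |Tb(w)|\Re w\leq|b(\phi(w))|\Re\phi(w)\leq C\|b\|\,\omega(\phi(w))^{-1/2}.
\]
For fixed $w$ we have $p(w_\nu)=o(|w_\nu+1|)$, so
$\omega(\phi(w_\nu))/\omega(w_\nu)=(1+o(1))(1+\tau(w_\nu))$. It follows that
\[
 |a(w)|^2(\Re w)^3\,\lim(1+\tau(w_\nu))\leq C\|a\|^2 .
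\]
Taking for $a$ the reproducing kernel of $A_0$ at $w$, we get $\lim\tau(w_\nu)\leq C$ for every
$w\in\HH$. Transfer $|I|^{-2}\mu|_I$ affinely to $[-\frac12,\frac12]$. By (b) these measures have a nonzero
weak limit $\tilde\mu$, and by \eqref{herglotz}
\[
 \int\frac{d\tilde\mu(t)}{|w-it|^2}\leq C,\qquad w\in\HH .
\]
Then $\tilde\mu(I')\leq C|I'|^2$ for all intervals $I'$, so $\tilde\mu=0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
We measure how far $\phi$ is from an affine map by
\[
 \eta(z)=\tau(z)-\Re p'(z)=2(\Re z)^2\int\frac{d\mu(t)}{|z-it|^4}>0 .
\]
Fix a small $\eps>0$ with $2\eps\leq\eps_1$ and $e^\eps\max_\Delta|\lambda|<1$.

\emph{Step 1: choice of orbits.} Say $\frac\pi2\in\Theta$, the other case being symmetric. The positive
harmonic function $H=\frac\pi2-\arg p$ tends to $0$ along a sequence of points $w$ with $v(w)\to0$. By the
weak type maximal inequality, there is a set of $y$ of positive measure with $|y-\Im w|\leq\Re w$ such that
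$H(x+iy)\leq CH(w)$ for $0<x\leq\Re w$. For almost every such $y$ the function $p$ has a nonzero limit at
$iy$. Then $v$ takes the value $\eps$ on this horizontal segment. We obtain a sequence of points $z_0$,
indexed by $\nu$, with
\[
 v(z_0)=\eps,\qquad\tau(z_0)\to0 .
\]
Write $z_n=x_n+iy_n=\phi^n(z_0)$. Let $n_*$ be the first $n$ with
\begin{equation}\label{stop}
 v(z_n)\leq\eps/2\qquad\text{or}\qquad\tau(z_n)\geq c_0\eps .
\end{equation}
It exists because $\phi$ has zero step. By Lemma \ref{regions}, for $n\leq n_*$ we have
\[
 \eps/4\leq v(z_n)\leq2\eps,\qquad\tau(z_n)\leq2c_0\eps\leq8c_0v(z_n).
\]

\emph{Step 2: $\max_{n\leq n_*}\eta(z_n)\to0$.} Suppose that $\eta(z_n)\geq c$ along a subsequence, where
$n=n(\nu)\leq n_*$. Since $\eta\leq2\tau$ and $\tau(z_0)\to0$, we have $n\to\infty$. By Lemma \ref{koenigs}
the maps $\psi(h-j)$, $0\leq j\leq n$, are defined on a hyperbolic disk of fixed radius about $z_n$. They send
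$z_n$ to $z_{n-j}$.

Conjugate by the affine automorphism of $\HH$ that takes $z_n$ to $1$, and pass to a subsequence. Then $\phi$
converges to a selfmap $\Phi$ with $\Re\Phi(z)\geq\Re z$. The maps above converge near $1$ to maps $\Psi_j$ with
\[
 \Psi_0=\mathrm{id},\qquad\Phi\circ\Psi_j=\Psi_{j-1},\qquad d(\Psi_j(1),1)\leq2\eps j .
\]
Also $\kappa_{z_n}$ converges to a zero free function $\kappa$ with $|\kappa|\leq2$. Let $F$ be a bounded analytic
function of the new variable. Apply $(C_\phi-\lambda)^{-1}$ to $\kappa_{z_n}F$ and take a normal limit. For each
$\lambda\in\Delta$ we get an analytic $f$ on $\HH$ with
\[
 f\circ\Phi-\lambda f=\kappa F,\qquad|f(z)|\leq C\|F\|_\infty e^{d(z,1)/2}.
\]

We now use a separate analyticity argument of Hartogs-Bernstein type. Identify $(\HH,1)$ with $(\D,0)$. Let
$\varrho\leq1$ be the largest radius such that all $\Psi_j$ extend to analytic maps of $\{|z|<\varrho\}$ into
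$\D$. On this disk $\lambda^jf\circ\Psi_j\to0$, since $e^\eps|\lambda|<1$. So there $f$ equals
\[
 \sum_{j\geq1}\lambda^{j-1}(\kappa F)(\Psi_j(z))=:\sum_{l\geq0}c_l(\lambda)z^l .
\]
The series on the left converges for all $\lambda\in\D$, and
$|c_l(\lambda)|\leq2\|F\|_\infty\varrho^{-l}/(1-|\lambda|)$. On $\Delta$ the growth bound for $f$ gives
$|c_l(\lambda)|\leq C\|F\|_\infty(l+1)^{1/2}$. Suppose that $\varrho<1$. By the two constants theorem there is a
$\varrho_1\in(\varrho,1)$, independent of $F$, such that $|c_l(\lambda)|\leq C\|F\|_\infty\varrho_1^{-l}$ for
$\lambda$ near $0$. Thus each $(\kappa F)\circ\Psi_j$ extends to $|z|<\varrho_1$, with a bound
$C_{j,z}\|F\|_\infty$.

Taking $F=1$ and $F=z$ shows that $\Psi_j$ extends meromorphically. Taking $F=z^N$ and letting $N\to\infty$ shows
that $|\Psi_j|\leq1$ off a discrete set. So every $\Psi_j$ maps $\{|z|<\varrho_1\}$ analytically into $\D$, contrary
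to the choice of $\varrho$. Hence $\varrho=1$, and $\Phi$ has a right inverse on $\HH$. By the Schwarz-Pick lemma it
is an automorphism. As $\Re\Phi(z)\geq\Re z$, it is affine with positive slope. This forces $\eta(z_n)\to0$, a
contradiction.

\emph{Step 3: $\sum_{n\leq n_*}m_n\to0$, where $m_n=\mu(I(z_n))/x_n^2$.} Let $\ell_n$ be the supremum of $|I|/x_n$
over closed intervals $I\subset I(z_n)$ with $\mu(I)\geq\eta_0|I|^2$. Then
$\eta_0\ell_n^2\leq m_n\leq C\eta(z_n)$, so $\max\ell_n\to0$. Covering $I(z_n)$ by intervals slightly longer than
$\ell_nx_n$ gives $m_n\leq C\ell_n$.

Let $L=\lceil400/\eps\rceil$. We claim that for large $\nu$
\begin{equation}\label{decay}
 \ell_n\leq\tfrac12\max_{|j|\leq L}\ell_{n+j},\qquad L\leq n\leq n_*-L .
\end{equation}
For $|j|\leq L$ we have $x_n/2\leq x_{n+j}\leq2x_n$. The numbers $y_{n+j}$ move monotonically, in steps of size between
$\eps x_n/10$ and $4\eps x_n$. So each subinterval of $3I(z_n)$ of length at most $x_n$ lies in some $I(z_{n+j})$.

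If \eqref{decay} fails, choose $I\subset I(z_n)$ with $\mu(I)\geq\eta_0|I|^2$ and
$|I|>\frac12x_n\max_j\ell_{n+j}$. Then $4|I|>x_{n+j}\ell_{n+j}$ for all $|j|\leq L$. Hence subintervals of $3I(z_n)$ of
length $4|I|$ have measure at most $16\eta_0|I|^2$, which gives (b) in Lemma \ref{rigidity}. Condition (a) also holds for
large $\nu$. Indeed $\ell_n\to0$, and by Step 2 the point $z_n$ avoids the compact set
$\{z:\Re z\geq\eps_1|z+1|,\ v(z)\geq\eps/4\}$. This contradicts Lemma \ref{rigidity} and proves \eqref{decay}.

Iterating \eqref{decay} gives $\ell_n\leq2^{-\lfloor\min(n,n_*-n)/L\rfloor}\max_j\ell_j$. Therefore
$\sum_nm_n\leq CL\max_j\ell_j\to0$.

\emph{Step 4: a telescoping sum.} Put $\Xi=pp''-\frac12(p')^2$, so that $\Xi'=pp'''$. With $z(s)=z_n+sp(z_n)$,
\[
 \Xi(z_{n+1})-\Xi(z_n)=6\int_0^1\!\!\int\frac{-p(z_n)\,p(z(s))}{(z(s)-it)^4}\,d\mu(t)\,ds .
\]
The numerator has modulus comparable to $\eps^2x_n^2$. Its argument is close to $0$, since $p$ is almost imaginary on the
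segment. For $t\notin I(z_n)$ the denominator has argument at most $\frac12$ in absolute value. Hence, for $n<n_*$,
\[
 \Re\big(\Xi(z_{n+1})-\Xi(z_n)\big)\geq\eps^2\big(c\,\eta(z_n)-Cm_n\big).
\]
By \eqref{herglotz} and the Cauchy-Schwarz inequality, $|pp''|\leq v\sqrt{2\tau\eta}$ and $|p'-\tau|^2\leq2\tau\eta$. So
Step 2 gives $\Xi(z_n)=-\frac12\tau(z_n)^2+o(1)$ uniformly for $n\leq n_*$. Sum over $n<n_*$, and use Step 3 and
$\tau(z_0)\to0$. We obtain
\[
 \tfrac12\tau(z_{n_*})^2+c\,\eps^2\sum_{n<n_*}\eta(z_n)\to0 .
\]
In particular the second alternative in \eqref{stop} fails at $n_*$ for large $\nu$.

The hyperbolic derivative of $\phi$ is $|1+p'|/(1+\tau)\geq1-\eta$. On $D(z_n,1)$ the map $\phi$ is injective and
$\eta\leq C\eta(z_n)$. Pulling back the geodesic from $z_{n+1}$ to $z_{n+2}$ gives
\[
 d(z_{n+1},z_{n+2})\geq(1-C\eta(z_n))\,d(z_n,z_{n+1}).
\]
Thus $d(z_{n_*},z_{n_*+1})/d(z_0,z_1)\to1$. By Lemma \ref{regions}(iii),
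$v(z_{n_*})\geq(1-o(1))\log(1+\eps)>\eps/2$. So the first alternative in \eqref{stop} fails as well. This contradiction
shows that there is no disk $\Delta$, and hence $\sigma(C_\phi)=\overline\D$.
\end{proof}

\section{Applications}
Note that $\overline\D=\Sigma([-\frac\pi2,\frac\pi2])$. So the theorem has the following consequence.

\begin{corollary}\label{cor:shape}
Let $\phi$ be parabolic of zero step. Then $\sigma(C_\phi)$ is the union of a closed disk centered at $0$ and a region
between two spirals. It either equals $\overline\D$ or meets the unit circle only at $1$. If
$d(\phi^n(z),\phi^{n+1}(z))\to0$ uniformly in $z$, then $r_\phi=0$ and Cowen's conjecture holds for $\phi$.
\end{corollary}
\begin{proof}
Under the last assumption $\phi^n(\HH)\subset U_\eps$ for large $n$, so $N_n$ vanishes outside $U_\eps$. The rest is
Theorem \ref{main}.
\end{proof}

\begin{corollary}\label{cor:bounded}
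Let $\phi(z)=z+p(z)$, where $p$ is bounded and $\inf\Re p>0$. Let $X$ be the cluster set of $p(z)$ as $\Re z\to\infty$. Then
\[
 \sigma(C_\phi)=\{0\}\cup\{e^{-ta}:t\geq0,\ a\in X\}.
\]
\end{corollary}
\begin{proof}
Here $v(z)$ is comparable to $1/\Re z$, and $\Re\phi^n\geq cn$. So $r_\phi=0$ and $\Theta_\phi=\arg X$.
\end{proof}

\begin{example}\label{ex:tangential}
Let $B=\prod_{n\geq1}b_{a_n}$ with $a_n=2^n+4^ni$, and let $p=1+B/2$. From $|1-b_a(z)|=2\Re a/|z+\bar a|$ we see that $p$ has
nontangential limit $1$ at $\infty$, and that $B/b_{a_n}\to1$ on $D(a_n,R)$ for every $R$. So $X$ is the disk
$|a-1|\leq\frac12$, and $\sigma(C_\phi)=\Sigma([-\frac\pi6,\frac\pi6])$. For $z+1$, whose displacement has the same
nontangential limit, the spectrum is $[0,1]$.
\end{example}

\begin{example}
Let $\phi(z)=z+\tanh z$. Here $v(z)\to0$ forces $\Re z\to\infty$, so $\Theta_\phi=\{0\}$. The map is inner, so by Frostman's
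theorem Littlewood's inequality is an equality for almost every $w$. Hence $r_\phi=1$ and $\sigma(C_\phi)=\overline\D$. Thus
$\Theta_\phi$ alone does not determine the spectrum.
\end{example}

\section{Questions}
\begin{question}
Theorem \ref{main} does not separate the parts of the spectrum. What is the essential spectrum of $C_\phi$, and what is the
Fredholm index on its complement?
\end{question}

\begin{question}
Let $0<\alpha<1$, and let $\phi$ be a composition factor of $(1-z\bar w)^{-\alpha}$ in the sense of \cite{Dahlin} that is
parabolic of zero step. Does the same description hold on the corresponding weighted Dirichlet space?
\end{question}

\begin{question}
What replaces $\Theta_\phi$ for parabolic composition factors of the Drury-Arveson kernel?
\end{question}

\end{document}
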